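\documentclass{article}
\usepackage{amsmath,amssymb,theorem,latexsym}
\theorembodyfont{\upshape}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\E}{\mathrm{E}}
\newcommand{\spr}{\mathrm{sp}}

\begin{document}

\title{\large\textbf{Vertex weights and exact asymptotics for\\ nearly regular induced subgraphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $f(n,c)$ be the largest integer such that every graph on $n$ vertices has an induced subgraph on at least $f(n,c)$ vertices whose maximum degree is at most $c$ times its minimum degree. Alon, Krivelevich and Sudakov asked how this function behaves for $c>1$. We show that $f(n,c)\sim\kappa(c)n/\ln n$, where $\kappa(c)=2(1-1/c)$ for $c\le2$ and $\kappa(c)=1+\ln(c/2)$ for $c\ge2$. We also show that, for $n^{2/3}(\ln n)^{1/3}\ll k\ll n$, the smallest difference between maximum and minimum degree that can be guaranteed in an induced subgraph on $k$ vertices is asymptotic to $k^2/(2n)$. The extremal examples are random graphs whose edge odds are built from products of vertex weights. The matching bounds for an arbitrary graph are obtained by solving for vertex weights on that graph.
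\end{abstract}

\section{Introduction}

\noindent Let $G$ be a simple graph with vertex set $[n]=\{1,\ldots,n\}$. A set $S$ of vertices, together with all edges between them, forms an \emph{induced subgraph} $G[S]$. We write $d_S(i)$ for the degree of $i$ in $G[S]$, and $\Delta(S)$ and $\delta(S)$ for the largest and the smallest of these degrees. For $c\ge1$, the subgraph is called \emph{$c$-nearly regular} if $\Delta(S)\le c\,\delta(S)$. Independent sets have this property for every $c$. Let $f(G,c)$ be the largest size of such a set $S$, and let $f(n,c)$ be the minimum of $f(G,c)$ over all graphs on $n$ vertices. How large is $f(n,c)$?\medskip

\noindent For $c=1$ the question is due to Erd\H{o}s, Fajtlowicz and Staton; see \cite{CG,E}. Ramsey's theorem gives $f(n,1)=\Omega(\ln n)$, and they conjectured that $f(n,1)/\ln n\to\infty$. The best upper bounds come from random graphs with unequal vertex weights. Improving on Bollob\'as (see \cite{CG}) and on \cite{AKS}, Dyson and McKay \cite{DM} recently proved that $f(n,1)\le(1+o(1))\sqrt{2en}$. Unequal weights are needed here, since $\mathcal G_{n,1/2}$ typically has a regular induced subgraph on about $n^{2/3}$ vertices \cite{KSW}.\medskip

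\noindent The case $c>1$ was introduced by Alon, Krivelevich and Sudakov \cite{AKS}. They proved that
$$
n^{1-O(1/c)}\le f(n,c)\le O(cn/\ln n)\qquad\textrm{for fixed }c>2.1,
$$
and that $f(n,1+\varepsilon)\ge n^{\varepsilon^2/(250\ln(1/\varepsilon))}$ for small fixed $\varepsilon$ and large $n$. They left the behavior of $f(n,c)$ for $c>1$ as an open problem, and we know of no better published bounds. Our purpose is to determine the function asymptotically, including the leading constant. Put
$$
\kappa(c)=\left\{\begin{array}{ll}2(1-1/c)&\textrm{for }1<c\le2;\\ 1+\ln(c/2)&\textrm{for }c\ge2.\end{array}\right.
$$
Also, let $\spr(n,k)$ be the smallest number such that every graph on $n$ vertices has a set $S$ of exactly $k$ vertices with $\Delta(S)-\delta(S)\le\spr(n,k)$. We prove that

\begin{itemize}
\item[(i)] $f(n,c)=(\kappa(c)+o(1))\,n/\ln n$ for every fixed $c>1$;
\item[(ii)] $\spr(n,k)=(1+o(1))\,k^2/(2n)$ if $k/n\to0$ and $k^3/(n^2\ln n)\to\infty$.
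\end{itemize}

\noindent Our extremal examples are versions of the \emph{generalized random graph} of Britton, Deijfen and Martin-L\"of \cite{BDM}. Each vertex $i$ has a weight $u_i$, and the edges appear independently with odds $r_{ij}=p_{ij}/(1-p_{ij})=u_iu_j$. The weights control the degrees $d_i$ through the identity
\begin{equation}\label{eq:gf}
\E\Big[\prod_i\zeta_i^{d_i}\Big]=\prod_{i<j}\frac{1+\zeta_i\zeta_jr_{ij}}{1+r_{ij}},
\end{equation}
which holds for arbitrary odds and in every induced subgraph. A large set can then be nearly regular only if most of its weights are close to each other. This gives the extremal graphs for (ii) and, after the odds have been damped by a distance factor, for (i).\medskip

\noindent The opposite bounds also involve vertex weights. When the odds above are small, the expected degree of $i$ is close to $u_i\sum_ju_j$. In a given graph we restrict this sum to the neighbors of $i$ and treat the weights as unknowns. We require each $u_i$ to be a prescribed function of the restricted sum, vanishing outside a window. As the window is moved across all possible values, the system must at some time have a solution of large mass. This solution is then rounded to a set of vertices.\medskip

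\noindent Section 2 contains the two lemmas behind this argument. Statement (i) is proved in Section 3 and statement (ii) in Section 4. Section 5 discusses what remains open, and the proof of the rounding lemma is placed in the Appendix.

\section{Balanced weights}

\noindent Let $A(t)$, $t_0\le t\le t_1$, be a smooth family of real symmetric $n\times n$ matrices. Let $\Phi(t,y)$ be a smooth function on $[t_0,t_1]\times\mathbb R$ with $0\le\partial_y\Phi\le M$ for some constant $M$. We say that $u\in\mathbb R^n$ is \emph{balanced at time $t$} if
$$
u_i=\partial_y\Phi(t,y_i)\quad\textrm{for all }i,\qquad\textrm{where }y=A(t)u.
$$
In particular $u_i\ge0$. The \emph{value} and the \emph{rate} of a balanced vector are
\begin{eqnarray*}
V(t,u)&=&\sum_i\Phi(t,y_i)-\tfrac12\langle u,A(t)u\rangle,\\
R(t,u)&=&-\sum_i\partial_t\Phi(t,y_i)-\tfrac12\langle u,A'(t)u\rangle.
\end{eqnarray*}
Along a smooth curve of balanced vectors, the value decreases at rate $R$. Such a curve need not exist, but the inequality that it would give is still true.

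\begin{lemma}\label{le:sweep}
Let $\rho$ be a continuous function such that $R(t,u)\le\rho(t)$ whenever $u$ is balanced at time $t$. Then there are vectors $u^0$ and $u^1$, balanced at times $t_0$ and $t_1$ respectively, with
$$
V(t_0,u^0)-V(t_1,u^1)\le\int_{t_0}^{t_1}\rho(t)\,dt.
$$
\end{lemma}

\noindent The ideas in the lemma come from critical point theory. It is a finite dimensional relative of the saddle point theorem \cite{R}, of Struwe's monotonicity trick \cite{St} and of the continuation estimate in Morse homology \cite{Sch}. The proof below needs only Brouwer's fixed point theorem.\medskip

\noindent\textbf{Proof:} Let $\chi$ be a smooth function on $\mathbb R^n$ with compact support that equals 1 in a neighborhood of $[0,M]^n$. For $z=(u,y)\in\mathbb R^{2n}$, define
$$
H(t,z)=\sum_i\Phi(t,y_i)+\tfrac12\chi(u)\langle u,A(t)u\rangle,\qquad L(t,z)=H(t,z)-\langle u,y\rangle.
$$
Gradients are taken with respect to $z$, and $|\nabla H|$ is bounded by a constant $B$. Suppose that $\nabla L(t,z)=0$. The derivatives in $y$ give $u_i=\partial_y\Phi(t,y_i)\in[0,M]$, so that $\chi=1$ near $u$. Since $A(t)$ is symmetric, the derivatives in $u$ then give $y=A(t)u$. Thus, at a critical point, $u$ is balanced, $L=V$ and $\partial_tL=-R\ge-\rho(t)$.\medskip

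\noindent For $N>0$, consider the equation $z'=N\nabla L(t,z)$. In the orthogonal coordinates $z_\pm=(u\pm y)/\sqrt2$ it reads
$$
z_+'=N(-z_++\nabla_+H),\qquad z_-'=N(z_-+\nabla_-H).
$$
The solution with $z_+(t_0)=0$ and $z_-(t_0)=v$ exists on all of $[t_0,t_1]$ and depends continuously on $v$. The map
$$
v\mapsto-\int_{t_0}^{t_1}Ne^{-N(s-t_0)}\nabla_-H(s,z(s))\,ds
$$
takes its values in the closed ball of radius $B$, and hence has a fixed point. For this $v$, variation of constants gives
$$
z_+(t)=\int_{t_0}^tNe^{-N(t-s)}\nabla_+H\,ds,\qquad z_-(t)=-\int_t^{t_1}Ne^{-N(s-t)}\nabla_-H\,ds.
$$
The solution therefore stays in the compact set $Q=\{|z_+|\le B,\ |z_-|\le B\}$, which does not depend on $N$.\medskip

\noindent Along this solution we have
\begin{equation}\label{eq:energy}
\frac d{dt}L(t,z(t))=\partial_tL+N|\nabla L|^2.
\end{equation}
As $L$ and $\partial_tL$ are bounded on $[t_0,t_1]\times Q$, it follows that $\int|\nabla L|^2dt=O(1/N)$. Hence there are times $\tau_0$ and $\tau_1$, within $N^{-1/2}$ of $t_0$ and $t_1$ respectively, at which $|\nabla L|^2=O(N^{-1/2})$. Along some sequence $N\to\infty$, the points $z(\tau_0)$ and $z(\tau_1)$ converge. Their limits are critical points of $L(t_0,\cdot)$ and $L(t_1,\cdot)$, and these define $u^0$ and $u^1$.\medskip

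\noindent Now fix $\varepsilon>0$. The part of $[t_0,t_1]\times Q$ where $\partial_tL\le-\rho(t)-\varepsilon$ is compact and contains no critical point, so $|\nabla L|$ is bounded away from 0 there. For large $N$, the right hand side of (\ref{eq:energy}) is consequently at least $-\rho(t)-\varepsilon$ on all of $[t_0,t_1]\times Q$. Integrate from $\tau_0$ to $\tau_1$, let $N\to\infty$ along the sequence, and then let $\varepsilon\to0$.\hfill$\Box$\medskip

\noindent From now on, $A$ is the adjacency matrix of $G$. A \emph{fractional set} is a vector $g\in[0,1]^n$. Its \emph{mass} is $|g|=\sum_ig_i$, and its \emph{degrees} are the numbers $(Ag)_i$ for $i$ in the support of $g$.

\begin{lemma}\label{le:round}
There is an absolute constant $C$ with the following property. If $b\ge2$ and all degrees of the fractional set $g$ are at most $b$, then the support of $g$ contains a set $S$ such that
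\begin{itemize}
\item[\rm(a)] $|g|\le|S|\le|g|+2$;
\item[\rm(b)] $|d_S(i)-(Ag)_i|\le C\sqrt{b\ln b}$ for all $i\in S$.
\end{itemize}
\end{lemma}

\noindent The point is that the error does not depend on $n$. The proof combines the binary rounding of Lov\'asz, Spencer and Vesztergombi \cite{LSV} with the local lemma; see the Appendix.

\section{Degrees with a prescribed ratio}

\begin{theorem}\label{th:ratio}
Fix $c>1$. As $n\to\infty$, we have:
\begin{itemize}
\item[\rm(a)] Every graph $G$ on $n$ vertices satisfies $f(G,c)\ge(\kappa(c)-o(1))\,n/\ln n$.
\item[\rm(b)] Some graph $G$ on $n$ vertices satisfies $f(G,c)\le(\kappa(c)+o(1))\,n/\ln n$.
\end{itemize}
\end{theorem}

\subsection{Weights on an arbitrary graph}

\noindent The weights below are chosen so that $u_i(Au)_i$ is at most 1, and is close to 1 where possible. Equality for all $i$ would be the classical problem of scaling $A$ to a doubly stochastic matrix \cite{Si}. Here we allow weights to vanish, and in return we keep their size under control.\medskip

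\noindent\textbf{Proof of Theorem \ref{th:ratio} (a):} Let $n\ge4$, write $F=f(G,c)$ and fix $c'\in(1,c)$. Put
$$
(x_0,x_1)=\left\{\begin{array}{ll}(1/c',\,1)&\textrm{if }c'\le2;\\ (1/2,\,\sqrt{c'/2})&\textrm{if }c'\ge2,\end{array}\right.
$$
and $\bar\psi(x)=\min\{1,1/x\}$ for $x>0$. Then $1/2\le x_0<1\le x_1$, and
$$
x_1^2/x_0=c',\qquad\int_{x_0}^{x_1}\bar\psi(x)\,dx=1-x_0+\ln x_1=\kappa(c')/2.
$$
Let $\psi$ be a smooth function that vanishes outside the interval $(x_0,x_1)$ and satisfies $0\le\psi\le\bar\psi$ in it. Write $\Psi(x)=\int_{-\infty}^x\psi$ and $\Lambda=\int\psi$. We apply Lemma \ref{le:sweep} with $A(t)=A$ and
$$
\Phi(t,y)=\Psi\big((y+1)e^{-t/2}\big),\qquad t_0=-2\ln x_1,\qquad t_1=\ln(4n).
$$
With $y=Au$ and $\xi_i=(y_i+1)e^{-t/2}$, a balanced vector satisfies
$$
u_i=e^{-t/2}\psi(\xi_i),\qquad R(t,u)=\tfrac12\sum_i\xi_i\psi(\xi_i).
$$
At time $t_0$ we have $\xi_i\ge x_1$, because $y_i\ge0$. Hence $u=0$ and $V=n\Lambda$. At time $t_1$ we have $\xi_i\le ne^{-t_1}+e^{-t_1/2}\le1/2\le x_0$. Hence $u=0$ and $V=0$.\medskip

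\noindent To bound the rate, let $u$ be balanced at time $t$ and define a fractional set by $g_i=\psi(\xi_i)/\bar\psi(\xi_i)$. Since $x\bar\psi(x)\le1$, we have
\begin{equation}\label{eq:rate}
R(t,u)\le|g|/2.
\end{equation}
For $i$ in the support of $g$ we have $x_0<\xi_i<x_1$, and so $1\le1/\bar\psi(\xi_i)\le x_1$. Thus $e^{t/2}u\le g\le x_1e^{t/2}u$ in each coordinate. Moreover $x_0e^{t/2}-1\le y_i\le x_1e^{t/2}$ on the support. It follows that the degrees of $g$ satisfy
\begin{equation}\label{eq:window}
x_0e^t-e^{t/2}\le(Ag)_i\le x_1^2e^t.
\end{equation}
Let $S$ be the set given by Lemma \ref{le:round} with $b=2x_1^2e^t\ge2$. Because $x_1^2/x_0<c$, there is a number $t_*\ge1$, depending only on $c$ and $c'$, such that for all $t\ge t_*$,
\begin{equation}\label{eq:tstar}
x_1^2e^t+C\sqrt{b\ln b}\le c\,\big(x_0e^t-e^{t/2}-C\sqrt{b\ln b}\big).
\end{equation}
For such $t$, the graph $G[S]$ is $c$-nearly regular by (\ref{eq:window}), so that $|g|\le|S|\le F$. For every $t$, the degrees in $G[S]$ are at most $(1+C)b$. Then $S$ contains an independent set of size at least $|S|/((1+C)b+1)$, and this size is at most $F$. By (\ref{eq:rate}), we conclude that
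$$
R(t,u)\le F/2\quad\textrm{for }t\ge t_*,\qquad R(t,u)\le C_1x_1^2e^tF\quad\textrm{for all }t,
$$
where $C_1$ is an absolute constant. We may therefore take $\rho(t)=F/2+C_1x_1^2e^tF\varrho(t)$, where $\varrho$ is continuous with values in $[0,1]$, equals 1 for $t\le t_*$ and vanishes for $t\ge t_*+1$. Lemma \ref{le:sweep} yields
$$
n\Lambda\le\tfrac12F\big(\ln n+C_2x_1^2e^{t_*}\big)
$$
with an absolute constant $C_2$. The right hand side does not depend on $\psi$, and $\Lambda$ can be taken arbitrarily close to $\kappa(c')/2$. Hence
\begin{equation}\label{eq:lower}
f(G,c)\ge\frac{\kappa(c')\,n}{\ln n+C_2x_1^2e^{t_*}}.
\end{equation}
Since $c'<c$ is arbitrary and $\kappa$ is continuous, part (a) follows.\hfill$\Box$\medskip

\noindent The bound (\ref{eq:lower}) also applies when the ratio tends to 1. For instance, it gives subgraphs of polynomial size for $c=1+n^{-a}$ with any $a<1/3$.

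\begin{prop}\label{pr:eps}
There is an absolute constant $C_3$ such that, for $n\ge4$ and $0<\varepsilon\le1$,
$$
f(n,1+\varepsilon)\ge\frac{\varepsilon n}{C_3\big(\ln n+\varepsilon^{-2}\ln(2/\varepsilon)\big)}.
$$
\end{prop}

\noindent\textbf{Proof:} Take $c=1+\varepsilon$ and $c'=1+\varepsilon/2$. Then $x_1=1$, $\kappa(c')\ge2\varepsilon/3$ and $cx_0-1\ge\varepsilon/3$. Thus (\ref{eq:tstar}) holds as soon as $e^t$ exceeds a large absolute constant times $\varepsilon^{-2}\ln(2/\varepsilon)$. Now use (\ref{eq:lower}).\hfill$\Box$

\subsection{The damped generalized random graph}

\noindent Fix $\theta\in(0,1/2)$, put $\gamma=\theta^{-2}$, and define
$$
W(s,s')=\frac\gamma2\,e^{(s+s')/2-\gamma|s-s'|}.
$$
We place the vertices at the points
$$
s_i=4\ln\ln n+ih,\qquad h=\frac{\ln n-6\ln\ln n}n,
$$
and join them independently with odds
$$
r_{ij}=hW(s_i,s_j)=u_iu_je^{-\gamma|s_i-s_j|},\qquad u_i=\sqrt{\gamma he^{s_i}/2}.
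$$
This is a generalized random graph in which edges between vertices of different weight are suppressed. Since $e^{s_n}=n/\ln^2n$ and $\gamma\ge1/2$, we have
\begin{equation}\label{eq:odds}
r_{ij}\le\tfrac12\gamma he^{s_i}=O(1/\ln n),
\end{equation}
so that $p_{ij}=(1-o(1))r_{ij}$ uniformly.\medskip

\noindent We first treat a continuous version of the model. Define
$$
\omega(x)=\left\{\begin{array}{ll}x&\textrm{for }x\le1;\\1+\ln x&\textrm{for }x\ge1,\end{array}\right.\qquad
\beta(c)=\left\{\begin{array}{ll}2(1-1/c)&\textrm{for }c\le2;\\c/2&\textrm{for }c\ge2,\end{array}\right.
$$
and note that $\kappa(c)=\omega(\beta(c))$. Also, put $\Gamma=e^\theta/(1-e^{-1/\theta})$, which tends to 1 as $\theta\to0$.

\begin{lemma}\label{le:cont}
Let $U$ be a finite union of compact intervals, with total length $|U|>0$ and left endpoint $\sigma_0$. Put $Y(s)=\int_UW(s,s')\,ds'$ and assume that $Y\le b$ on $U$. Then:
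\begin{itemize}
\item[\rm(a)] $|U|\le\omega(\Gamma be^{-\sigma_0})$.
\item[\rm(b)] If $c>1$ and $Y(\sigma_0)\ge b/c$, then $be^{-\sigma_0}\le c^{\theta/2}\beta(c)/(1-\theta^2)$.
\end{itemize}
\end{lemma}

\noindent\textbf{Proof:} On each component of the complement of $U$, the function $Y$ is a non-negative combination of $e^{(1/2+\gamma)s}$ and $e^{(1/2-\gamma)s}$, and hence convex. It also tends to 0 at $\pm\infty$. Therefore $Y\le b$ on the whole line.\medskip

\noindent For every $\sigma$, it follows that
\begin{eqnarray*}
be^{\theta-\sigma}&\ge&\int_{\sigma-\theta}^\infty e^{-s}Y(s)\,ds\\
&\ge&\int_{U\cap[\sigma,\infty)}\int_{s'-\theta}^{s'+\theta}\frac\gamma2\,e^{(s'-s)/2-\gamma|s-s'|}\,ds\,ds'\\
&\ge&(1-e^{-\gamma\theta})\,|U\cap[\sigma,\infty)|,
\end{eqnarray*}
where the last step uses $e^x+e^{-x}\ge2$. Thus $|U|\le\sigma-\sigma_0+\Gamma be^{-\sigma}$ for all $\sigma\ge\sigma_0$. The choice $\sigma=\max\{\sigma_0,\ln(\Gamma b)\}$ gives (a).\medskip

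\noindent For (b), put $a=b/c$ and $Z(s)=e^{-s/2}Y(s)$. This function is the convolution of $\frac\gamma2e^{-\gamma|s|}$ with $e^{s/2}\mathbf 1_U(s)$. It is positive and continuously differentiable, and away from the endpoints of the intervals it satisfies
$$
Z-\gamma^{-2}Z''=e^{s/2}\mathbf 1_U.
$$
Moreover $Z'=\gamma Z$ on $(-\infty,\sigma_0]$. For $s\ge\sigma_0$ we have $Z(s)\le be^{-\sigma_0/2}\le cZ(\sigma_0)$. Hence $Z'/Z$ cannot exceed $1/\theta$ on all of $[\sigma_0,\sigma_0+\theta\ln c]$. Let $\sigma_1$ be the first point of this interval at which $Z'/Z=1/\theta=\theta\gamma$. Then $Z'>0$ on $[\sigma_0,\sigma_1]$.\medskip

\noindent The function $Z^2-(Z'/\gamma)^2$ vanishes at $\sigma_0$ and has derivative $2Z'e^{s/2}\mathbf 1_U$. Integrating up to $\sigma_1$, we obtain
$$
(1-\theta^2)Z(\sigma_1)^2\le2e^{\sigma_1/2}\big(Z(\sigma_1)-Z(\sigma_0)\big).
$$
The number $x=e^{\sigma_0/2}Z(\sigma_1)$ lies in $[a,b]$, and the last inequality gives
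$$
(1-\theta^2)\,e^{-\sigma_0}\le c^{\theta/2}\,\frac{2(x-a)}{x^2}.
$$
The fraction is largest at $x=\min\{b,2a\}$, where it equals $\beta(c)/b$.\hfill$\Box$\medskip

\noindent\textbf{Proof of Theorem \ref{th:ratio} (b):} For $X\subseteq S\subseteq[n]$, write $D(X,S)=\sum_{i\in X}d_S(i)$, and let $\bar D(X,S)$ and $\bar d_S(i)$ denote expected values. Put $\tau=(\ln n)^{-1/2}$. We apply (\ref{eq:gf}) in $G[S]$ with $\zeta_i=e^{\pm\tau}$ on $X$ and $\zeta_i=1$ elsewhere. The factor for the pair $ij$ equals $1+p_{ij}(e^{\pm\tau m}-1)$, where $m\in\{0,1,2\}$ is the number of its ends in $X$. For $\tau\le1/2$, this is at most $\exp\{p_{ij}m(\pm\tau+2\tau^2)\}$. Hence
$$
\E\big[e^{\pm\tau(D-\bar D)}\big]\le e^{2\tau^2\bar D}.
$$
By Markov's inequality, the bound
\begin{equation}\label{eq:disc}
|D(X,S)-\bar D(X,S)|\le2\tau\bar D(X,S)+2n/\tau
\end{equation}
fails with probability at most $2e^{-2n}$. There are $3^n$ pairs $(X,S)$, so we can fix a graph $G$ in which (\ref{eq:disc}) holds for all of them.\medskip

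\noindent Suppose that $G[S]$ is $c$-nearly regular. All error terms below are uniform in $S$. Put $a=\max\{\delta(S),\ln^3n\}$ and $b=ca$, so that $\Delta(S)\le b$. Define
$$
X_+=\{i\in S:\bar d_S(i)>(1+5\tau)b\},\qquad X_-=\{i\in S:\bar d_S(i)<(1-3\tau)a\},
$$
except that we take $X_-$ to be empty if $\delta(S)<\ln^3n$. For large $n$, (\ref{eq:disc}) gives
$$
b|X_+|\ge(1+\tau)b|X_+|-2n/\tau,\qquad a|X_-|\le(1-\tau)a|X_-|+2n/\tau.
$$
Each of the two sets therefore has at most $2n/(\tau^2a)\le2n/\ln^2n$ elements. Let $S'=S\setminus(X_+\cup X_-)$, which we may assume is non-empty, and let $U=\bigcup_{i\in S'}[s_i-h,s_i]$. Define $Y$ and $\sigma_0$ as in Lemma \ref{le:cont}.\medskip

\noindent If $i\in S'$ and $s\in[s_i-h,s_i]$, then $Y(s)=(1+o(1))\sum_{j\in S'}r_{ij}$, where the sum includes $j=i$. By (\ref{eq:odds}), the vertices of $X_+\cup X_-$ contribute $O(e^s/\ln n)$ to $\bar d_S(i)$. Hence
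\begin{equation}\label{eq:Y}
(1-o(1))\,\bar d_S(i)-O(e^s/\ln n)\le Y(s)\le b',
\end{equation}
where $b'=(1+o(1))b$. We claim that
\begin{equation}\label{eq:edge}
b'e^{-\sigma_0}\le\frac{c^{\theta/2}\beta(c)}{1-\theta^2}+o(1).
\end{equation}
This is clear if $be^{-\sigma_0}\le\beta(c)$. Otherwise $e^{\sigma_0}=O(a)$. Since $e^{\sigma_0}\ge\ln^4n$, we then have $a>\ln^3n$ for large $n$, that is, $a=\delta(S)$. The vertices of $S'$ thus satisfy $\bar d_S(i)\ge(1-3\tau)a$, and (\ref{eq:Y}) gives $Y(\sigma_0)\ge(1-o(1))a\ge b'/(c+o(1))$. Now (\ref{eq:edge}) follows from Lemma \ref{le:cont} (b).\medskip

\noindent Finally, $|U|=h|S'|$ and $1/h\sim n/\ln n$. By Lemma \ref{le:cont} (a) and (\ref{eq:edge}),
$$
|S|\le\frac{|U|}h+\frac{4n}{\ln^2n}\le\left(\omega\Big(\frac{\Gamma c^{\theta/2}\beta(c)}{1-\theta^2}\Big)+o(1)\right)\frac n{\ln n}.
$$
As $\theta\to0$, the constant tends to $\omega(\beta(c))=\kappa(c)$.\hfill$\Box$

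\section{Degrees with a prescribed difference}

\noindent We now measure irregularity by $\Delta(S)-\delta(S)$. In this problem the generalized random graph is extremal without any damping.

\begin{theorem}\label{th:diff}
\begin{itemize}
\item[\rm(a)] There is an absolute constant $C_4$ such that, for $2\le k<n$,
$$
\spr(n,k)\le\frac{k^2}{2(n-k)}+C_4\sqrt{k\ln k}.
$$
\item[\rm(b)] If $k/n\to0$ and $k^3/(n^2\ln n)\to\infty$, then $\spr(n,k)\sim k^2/(2n)$.
\end{itemize}
\end{theorem}

\noindent\textbf{Proof:} To prove (a), fix a graph $G$ and a number $w>k^2/(2(n-k))$, so that $wn>wk+k^2/2$. Choose a smooth function $\psi$ with values in $[0,1]$ that vanishes outside $(0,w)$ and whose integral $\Lambda$ satisfies
\begin{equation}\label{eq:area}
n\Lambda>wk+k^2/2.
\end{equation}
Let $\Psi(x)=\int_{-\infty}^x\psi$ and let $J$ be the matrix of all ones. We apply Lemma \ref{le:sweep} on $[0,1]$ with
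$$
A(t)=A-tJ,\qquad\Phi(t,y)=\Psi\big(y+(1-t)w\big).
$$
A balanced vector $u$ is now a fractional set, and its rate is $R=w|u|+|u|^2/2$. At time 0 we have $y=Au\ge0$, so that $u=0$ and $V=n\Lambda$. At time 1 we have $y=(A-J)u\le0$, so that $u=0$ and $V=0$. If every balanced vector had mass at most $k$, the lemma would contradict (\ref{eq:area}). Hence there is a time $t$ and a balanced vector $u$ with $|u|>k$.\medskip

\noindent On the support of $u$ we have $0<(Au)_i-t|u|+(1-t)w<w$. The fractional set $g=ku/|u|$ therefore has mass $k$, and its degrees lie in an interval of length $w$. Apply Lemma \ref{le:round} with $b=k$ and delete at most two vertices. This leaves a set $S$ of exactly $k$ vertices with $\Delta(S)-\delta(S)\le w+2C\sqrt{k\ln k}+2$, and (a) follows.\medskip

\noindent Under the assumptions of (b), the bound in (a) is $(1+o(1))k^2/(2n)$. For the matching bound, fix $\eta\in(0,1/4)$ and consider the generalized random graph with
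$$
u_i=\sqrt{\frac{\lambda_i}{1-\lambda_i}},\qquad\lambda_i=\eta+(1-2\eta)\frac in.
$$
These weights are a deterministic version of those used by Dyson and McKay \cite{DM}. We have $p_{ij}=p(\lambda_i,\lambda_j)$, where the function $p$ on $[\eta,1-\eta]^2$ is given by
$$
\frac{p(x,x')}{1-p(x,x')}=\sqrt{\frac{xx'}{(1-x)(1-x')}}.
$$
The derivative $\partial_xp$ is positive and continuous, and it equals $1/2$ when $x=x'$.\medskip

\noindent Fix a set $S$ of $k$ vertices and put $m=\lfloor\eta k\rfloor$. Let $S_-$ consist of the $m$ smallest elements of $S$, and $S_+$ of the $m$ largest. Take $i\in S_+$ and $i'\in S_-$. Then $p_{ij}\ge p_{i'j}$ for all other $j$. If $j$ is one of the $k-2m$ middle elements of $S$, then $[\lambda_{i'},\lambda_i]$ contains an interval of length $(1-2\eta)^2k/n$ that includes $\lambda_j$. Since $k/n\to0$, we get
$$
p_{ij}-p_{i'j}\ge\big(\tfrac12-o(1)\big)(1-2\eta)^2k/n
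$$
for such $j$. For large $n$, it follows that
$$
\E[d_S(i)-d_S(i')]\ge\mu:=(1-2\eta)^4\frac{k^2}{2n}.
$$
Thus $T=\sum_{i\in S_+}d_S(i)-\sum_{i\in S_-}d_S(i)$ has mean at least $m\mu$.\medskip

\noindent For $\tau>0$, we apply (\ref{eq:gf}) in $G[S]$ with $\zeta_i=e^{-\tau}$ on $S_+$, $\zeta_i=e^\tau$ on $S_-$ and $\zeta_i=1$ elsewhere. By Hoeffding's lemma, the factor for the pair $ij$ is at most $\exp\{p_{ij}\ell+\ell^2/8\}$, where $\ell=\ln(\zeta_i\zeta_j)$. Here $|\ell|\le2\tau$, and $\ell\ne0$ for at most $2mk$ pairs. Hence $\E[e^{-\tau T}]\le\exp\{-\tau m\mu+mk\tau^2\}$. With $\tau=\eta\mu/(2k)$, Markov's inequality gives
$$
P\big(T\le(1-\eta)m\mu\big)\le\exp\Big\{-\frac{\eta^2m\mu^2}{4k}\Big\}=\exp\{-\Omega(k^4/n^2)\}.
$$
There are at most $e^{k\ln n}$ sets $S$, and $k\ln n=o(k^4/n^2)$. With probability tending to 1, all of them therefore satisfy $\Delta(S)-\delta(S)\ge T/m>(1-\eta)\mu$. Since $\eta$ is arbitrary, (b) follows.\hfill$\Box$

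\section{Concluding comments}

\noindent Two measures of near regularity have been considered, and for both of them the guarantee that holds in every graph has been found up to a factor $1+o(1)$. The two halves of each proof are closely related. In the random examples, weights are assigned so that every window of degrees is occupied by equally few vertices. In an arbitrary graph, Lemma \ref{le:sweep} shows that some window is occupied by at least that many.\medskip

\noindent The change of formula at $c=2$ can be read off from Lemma \ref{le:cont}. In the damped graph, a vertex at position $s$ has degree about $e^s$, but the leftmost vertex of a subgraph keeps at most about half of its neighbors. For $c>2$ there is room for this loss, and the subgraph may contain a whole interval of vertices. For $c<2$ the subgraph has to be thinned almost everywhere.\medskip

\noindent The conjecture of Erd\H{o}s, Fajtlowicz and Staton on $f(n,1)$ is not settled by these arguments. The obstacle lies in the rounding. The proof of Theorem \ref{th:diff} (a) shows that every graph has a fractional set of mass $(1-o(1))\sqrt{2n}$ whose degrees differ by less than 1. This has the same order as the upper bound in \cite{DM}, but Lemma \ref{le:round} introduces an error of order $\sqrt{k\ln k}$. For the same reason, we do not know the order of $\spr(n,k)$ for $k$ below $n^{2/3}$. It would also be of interest to find the subgraphs in polynomial time, since Brouwer's theorem does not provide an efficient algorithm.

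\section*{Appendix}

\noindent We use the local lemma in the following form; see \cite{AS}. Suppose that each of finitely many events has probability at most $q$ and is mutually independent of all but at most $d$ of the others. If $eq(d+1)\le1$, then with positive probability none of them occurs.\medskip

\noindent\textbf{Proof of Lemma \ref{le:round}:} For $b\ge2$, put $D_j=2^{j+1}b$. There is an absolute constant $C_0$ such that
\begin{equation}\label{eq:sum}
1+\sum_{j\ge1}2^{-j}\Big(1+\sqrt{8D_j\ln D_j}\Big)\le C_0\sqrt{b\ln b}.
\end{equation}
We may assume that the right hand side is at most $b$. Indeed, this holds when $b$ exceeds an absolute constant $b_0$, and a smaller $b$ can be replaced by $b_0$ at the cost of increasing $C$.\medskip

\noindent Choose $l$ with $2^l\ge n$, and round every coordinate of $g$ up to a multiple of $2^{-l}$. The resulting fractional set $g^l$ has the same support as $g$. Its mass and its degrees exceed those of $g$ by at most 1. We now construct fractional sets $g^{l-1},\ldots,g^0$ with decreasing supports, such that the coordinates of $g^j$ are multiples of $2^{-j}$.\medskip

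\noindent Suppose that $j\ge1$ and that $g^j$ has support $S_j$ and degrees at most $2b$. Every vertex then has at most $D_j$ neighbors in $S_j$ if it belongs to $S_j$. Split the vertices whose coordinate is an odd multiple of $2^{-j}$ into pairs, with at most one vertex left over. For each pair, a fair coin decides which of the two coordinates is raised by $2^{-j}$, and the other one is lowered by the same amount. The leftover coordinate, if there is one, is raised. This defines a fractional set $g^{j-1}$ with support in $S_j$. Its mass exceeds that of $g^j$ by 0 or $2^{-j}$.\medskip

\noindent For $i\in S_j$ we have
$$
(Ag^{j-1})_i-(Ag^j)_i=2^{-j}(T_i+\varepsilon_i),
$$
where $\varepsilon_i\in\{0,1\}$ comes from the leftover vertex and $T_i$ is a sum of at most $D_j$ independent random signs. By Hoeffding's inequality, the event $|T_i|>\sqrt{8D_j\ln D_j}$ has probability at most $2D_j^{-4}$. Each coin affects at most $2D_j$ of these events, so each event is mutually independent of all but at most $2D_j^2$ of the others. As $D_j\ge8$, we have $2eD_j^{-4}(2D_j^2+1)\le1$. The coins can therefore be chosen so that none of the events occurs.\medskip

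\noindent By (\ref{eq:sum}), the degree of a vertex that remains in the support has changed by at most $C_0\sqrt{b\ln b}\le b$ in total. The degrees thus stay at most $2b$, and the construction can be continued. The final vector $g^0$ is the indicator of a set $S$ that satisfies (b). The mass never decreases, and its total increase is at most $1+\sum_{j\ge1}2^{-j}=2$, which gives (a).\hfill$\Box$

\end{document}
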